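# A topological 4-manifold is a CW complex only if it is smoothable

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a topological 4-manifold is homeomorphic to a CW complex if and only if it is smoothable. More precisely, any CW structure on a compact 4-manifold yields a handle decomposition with one $i$-handle for each $i$-cell. In particular, Freedman's $E_8$ manifold is a closed manifold that is not homeomorphic to any CW complex. Dimension four was the last dimension in which the existence of CW structures on manifolds was open.

## 1. Introduction

Freedman and Zuddas [FZ] showed that every compact topological 4-manifold is determined by a finite amount of data. Their certificate is indirect: it consists of a triangulated piece of a punctured manifold and a piece of an $h$-cobordism. The classical way to describe a compact manifold in finite terms is to decompose it into cells. Whether this is always possible in dimension four is a long-standing problem; see [Ma, §2.2] and [KPR, §2].

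The following was known.

- Every closed manifold of dimension $n\ne4$ is homeomorphic to a CW complex. This is due to Radó and Moise for $n\le3$, to Kirby and Siebenmann [KS] for $n\ge6$, and to Quinn [Q1] for $n=5$.
- Every compact manifold is homotopy equivalent to a finite complex [KS]. Every connected noncompact 4-manifold is smoothable [Q1].
- A 4-manifold has a handle decomposition if and only if it is smoothable [FQ, Chapter 9].
- Freedman's $E_8$ manifold [F] has no simplicial triangulation, by work of Casson [AM]. Perelman's theorem implies that every triangulable 4-manifold is smoothable.

The arguments for triangulations use links of vertices. A CW complex has no links: its attaching maps are arbitrary continuous maps, and its cells need not be locally flat in the manifold. We make no regularity assumption on the cells.

**Theorem A.** *A topological 4-manifold, with or without boundary, is homeomorphic to a CW complex if and only if it is smoothable. If a compact 4-manifold has a CW structure with $c_i$ cells of dimension $i$, then it has a smooth structure admitting a handle decomposition with $c_i$ handles of index $i$, for $0\le i\le4$.*

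Thus neither the $E_8$ manifold nor the contractible manifold bounded by the Poincaré sphere has a CW structure. Together with the results above, Theorem A settles the problem in all dimensions.

**Corollary.** *A closed topological manifold fails to be homeomorphic to a CW complex exactly when it is a nonsmoothable 4-manifold.*

For a map $g:Y\to X$, write
$$N(g)=\bigl(Y\times[0,1]\sqcup X\bigr)\big/\,(y,1)\sim g(y)$$
for its mapping cylinder. We identify $Y$ with $Y\times0$ and write $\pi:N(g)\to X$ for the projection. Theorem A follows from a statement about mapping cylinder neighbourhoods.

**Theorem B.** *Let $g:Y\to X$ be a map from a closed 3-manifold, possibly empty or disconnected, to a finite CW complex. If $N(g)$ is a 4-manifold with boundary $Y$, then it has a handle decomposition with one $i$-handle for each $i$-cell of $X$.*

**Outline.** We trade the top-dimensional cells of $X$ for handles, one dimension at a time. Over an open top cell of dimension $k\le 3$, duality shows that the fibres of $g$ have the Čech cohomology of $S^{3-k}$. Kneser–Haken finiteness shows that, off a locally finite set, they have arbitrarily small neighbourhoods $D^k\times S^{3-k}$ (§§3–4). We can then make $g$ a product over a small disc (§5), which produces a $k$-handle. The rest of the cell is collapsed onto the lower skeleton.

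We do not need the intermediate spaces to be manifolds. It is enough that they are homology manifolds in which deleting a point does not change local fundamental groups (§§6–7). At the end only cones on homotopy 3-spheres remain, and these are 4-balls.

**Sources of ideas.** The use of finiteness theorems to control the fibres of acyclic maps of 3-manifolds goes back to McMillan [Mc] and Wright [W]. Mapping cylinder neighbourhoods of graphs and of 3-manifolds in dimension four were studied by Bryant–Lacher [BL] and Lacher–Wright [LW]. The cases $k=1,3$ of §4 are close to those works. Section 5 is related to Husch's approximation of approximate fibrations on 3-manifolds [Hu].

## 2. Tools

Homology has integer coefficients. "Simply connected" includes nonempty and connected. A *$\pi_1$-isomorphism* is a map between path-connected spaces that induces an isomorphism on $\pi_1$. We triangulate all 3-manifolds and take their submanifolds to be PL. The closed unit disc in $\mathbb R^k$ is $D^k$. An *open ball* in $\mathbb R^k$ is any open subset homeomorphic to $\mathbb R^k$; Euclidean balls are called *round*.

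Besides the loop theorem, we use the following results.

**(T1) The Poincaré conjecture** (Perelman; see [MT]). A compact simply connected 3-manifold whose boundary consists of spheres is $S^3$ minus the interiors of disjoint balls.

**(T2) Finiteness.** For each compact orientable 3-manifold $P_0$ there is an integer $h$ with the following properties.

- (a) Among more than $h$ disjoint compact connected 3-dimensional submanifolds of $\operatorname{int}P_0$ bounded by spheres, one is simply connected.
- (b) Among more than $h$ disjoint closed connected orientable incompressible surfaces of positive genus in $\operatorname{int}P_0$, two are *parallel*, that is, they cobound a product.

Part (a) follows from Grushko's theorem. Part (b) is Haken's theorem [H], [J, III.20]. It is often stated for irreducible $P_0$. The general case follows by choosing the spheres of a prime decomposition disjoint from the surfaces.

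**(T3) Cellular approximation** [A], [S]. Let $f:V\to V'$ be a proper surjection between 3-manifolds without boundary, each of whose fibres has arbitrarily small 3-ball neighbourhoods. For every continuous $\varepsilon:V'\to(0,\infty)$ there is a homeomorphism $p:V\to V'$ with $d(p,f)<\varepsilon\circ f$.

A *homology 4-manifold* is a Euclidean neighbourhood retract (ENR) with the local homology groups of $\mathbb R^4$ at every point. Finite CW complexes, and mapping cylinders of maps between compact ENRs, are ENRs.

**(T4) Duality** [B, Chapter V]. A simply connected homology 4-manifold is orientable. If $A$ is closed in an oriented homology 4-manifold $Z$, then $H_i(Z,Z-A)\cong\check H^{4-i}_c(A)$, naturally for open inclusions.

**(T5) Cell-like maps** [L]. A proper surjection between ENRs is *cell-like* if its fibres have trivial shape, for example if they are contractible. This holds if and only if the map is a homotopy equivalence over every open subset of the target. Composites of such maps are cell-like. If the domain of such a map is a homology 4-manifold, so is the target.

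**(T6) Quinn's resolution theorems** [Q1, §2.6], [Q2]. Let $Z$ be a homology 4-manifold.

- (a) If each component of $Z$ has an open subset homeomorphic to $\mathbb R^4$, there is a cell-like map onto $Z$ from a 4-manifold without boundary.
- (b) If $f_i:M_i\to Z$, $i=1,2$, are two such maps and $\varepsilon:Z\to(0,\infty)$ is continuous, there is a homeomorphism $p:M_1\to M_2$ with $d(f_2p,f_1)<\varepsilon\circ f_1$.

The hypothesis in (a) makes Quinn's resolution obstruction vanish. The conclusion for the $E_8$ manifold does not need (T6); see §8.

## 3. Level surfaces

**Lemma 3.1.** *Let $P$ be a connected orientable 3-manifold without boundary and $u:P\to(0,1)$ a proper map. Suppose that $u^{-1}(J)\to P$ is a homology isomorphism for every nonempty open interval $J\subset(0,1)$. Then $P$ has two ends, and they are separated by a closed connected orientable surface $\Sigma$ for which $H_1(\Sigma)\to H_1(P)$ is an isomorphism.*

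*Proof.* Each $u^{-1}(J)$ is nonempty and connected, so $P$ has two ends, which we call left and right. Any two homology classes have disjoint representatives. Hence the intersection pairing $H_2(P)\times H_1(P)\to\mathbb Z$ vanishes, and every closed connected orientable surface separates $P$.

Call such a surface a *cross-section* if it separates the ends. Equivalently, it has odd intersection number with a proper line running from one end to the other. Every $u^{-1}(J)$ contains a cross-section: take a suitable component of a generic level set of a PL approximation to $u$.

For any cross-section $\Sigma$, each side contains some $u^{-1}(J)$, so its first homology maps onto $H_1(P)$. By Mayer–Vietoris, $H_1(\Sigma)\to H_1(P)$ is onto. It remains to achieve injectivity.

Choose a compact submanifold $P_0$ whose interior contains $u^{-1}[\frac13,\frac23]$. Take $h$ from (T2) and put $n=2h+1$. Choose disjoint open intervals $J_1,\dots,J_n\subset[\frac13,\frac23]$ and set $P_i=u^{-1}(J_i)$. Consider families of disjoint cross-sections $\Sigma_1,\dots,\Sigma_n\subset\operatorname{int}P_0$ such that
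$$\Sigma_i-P_i\ \text{ lies in the interior of a finite union of disjoint discs in }\Sigma_i. \tag{1}$$
Such families exist. Take one of least total genus. If it contains a sphere we are done, so suppose it does not.

Every $\Sigma_i$ is incompressible in $P_0$. Otherwise, the usual innermost circle argument gives a compressing disc for some $\Sigma_j$ whose interior misses the whole family. Isotope this disc so that its boundary avoids the discs in (1), and compress. One component of the result is a cross-section. It has smaller genus and still satisfies (1), a contradiction.

Some $\Sigma_i$ is parallel both to a member on its left and to a member on its right. Otherwise, either $h+1$ members have no parallel member on their left, or $h+1$ have none on their right. No two of these would be parallel, contrary to (T2b). So there is an embedded product $\Sigma_i\times[-1,1]$ with middle level $\Sigma_i$ and boundary $\Sigma_j\cup\Sigma_l$, where $j,l\ne i$.

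Let $\alpha\in H_1(\Sigma_i)$ vanish in $H_1(P)$, and let $\beta\in H_1(\Sigma_i)$ be arbitrary. By (1), $\beta$ is represented by a cycle in $\Sigma_i\cap P_i$. Likewise, the copies of $\alpha$ in $\Sigma_j$ and $\Sigma_l$ are represented by cycles $\alpha_j\subset\Sigma_j\cap P_j$ and $\alpha_l\subset\Sigma_l\cap P_l$. These cobound a 2-chain in the product, and its intersection number with $\beta$ is $\pm\alpha\cdot\beta$.

The cycles $\alpha_j,\alpha_l$ are null-homologous in $P$, so they bound in $P_j,P_l$ respectively. These sets miss $\beta$. Capping off the chain therefore gives a 2-cycle in $P$ whose intersection number with $\beta$ is $\pm\alpha\cdot\beta$. This number is zero. Since $\beta$ was arbitrary and the intersection form of $\Sigma_i$ is unimodular, $\alpha=0$. ∎

## 4. Homology bundles

In §§4–6, fix $k\in\{1,2,3\}$ and put $B=\operatorname{int}D^k$ and $S=S^{3-k}$. For a map $g:W\to B$, write $W_O=g^{-1}(O)$ and $K_x=g^{-1}(x)$.

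**Definition.** A *homology bundle* is a proper map $g:W\to B$ from an orientable 3-manifold without boundary, together with a map $w:W\to S$, such that
$$(g,w):W_O\to O\times S\ \text{ is a homology isomorphism for every open }O\subset B. \tag{2}$$

Condition (2) is equivalent to:
$$w|K_x:K_x\to S\ \text{ is a Čech cohomology isomorphism for every }x\in B. \tag{3}$$
Indeed, (2) gives (3) on passing to the limit over balls about $x$. Conversely, (3) says that $(g,w)$ induces an isomorphism between the Leray sheaves of two proper maps to $B$. The Leray spectral sequence gives an isomorphism on integral cohomology over every $O$, and hence on homology.

Let $O$ be nonempty, open and connected. By (2), $W_O$ is connected if $k\le2$. If $k=3$, it has two components $W_O^\pm$, distinguished by $w$.

A *block* at $x$ is a compact 3-manifold neighbourhood $E$ of $K_x$ of the following kind.

- For $k=1$: $E$ is connected and is bounded by two spheres.
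- For $k=2$: $E$ is connected, $\partial E$ is a torus, and $H_1(\partial E)\to H_1(W-K_x)$ is an isomorphism.
- For $k=3$: $E$ has two components, each bounded by one sphere.

Call $x$ *regular* if every neighbourhood of $K_x$ contains a block at $x$ homeomorphic to $D^k\times S$. This depends only on the pair $(W,K_x)$.

**Proposition 4.1.** *For a homology bundle, each compact subset of $B$ contains only finitely many irregular points.*

*Proof.* We first show that every fibre has arbitrarily small blocks. Let $U$ be a small round ball centred at $x$. By (2), Lemma 3.1 applies to each component of $W_{U-x}$, with $u$ a multiple of $|g-x|$. It gives one sphere in each of the two components if $k$ is odd, and a torus if $k=2$. The union of $K_x$ with the closed inner sides of these surfaces is a block in $W_U$. For $k=2$, this uses that $H_1(W_{U-x})\to H_1(W_{B-x})$ is an isomorphism, by (2).

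Now suppose that a compact subset of $B$ contains infinitely many irregular points. Let $P_0\subset W$ be a compact submanifold whose interior contains its preimage, and take $h$ from (T2). At $2h+1$ of the irregular points $x_i$, choose disjoint blocks $E_i\subset\operatorname{int}P_0$, none homeomorphic to $D^k\times S$.

If $k$ is odd, each $E_i$ has a component that is not simply connected, by (T1). This contradicts (T2a).

Let $k=2$. The torus $\partial E_i$ is $\pi_1$-injective in $W-K_{x_i}$, so any compressing disc for it lies in $E_i$. Cutting $E_i$ along such a disc gives a connected manifold bounded by one sphere. This is not a ball, since $E_i$ is not a solid torus. By (T1) and (T2a), at most $h$ of the tori are compressible in $P_0$. By (T2b), two of the others, say $\partial E_i$ and $\partial E_j$, cobound a product. Its union with $E_i$ and $E_j$ is a closed 3-manifold in the connected noncompact manifold $W$, which is impossible. ∎

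We will compute fundamental groups with the following observation.

**Lemma 4.2.** *Let $f:V\to O$ be a map of connected manifolds such that the preimage of every nonempty connected open set is nonempty and connected. Let $\Gamma$ be a normal subgroup of $\pi_1V$. Suppose that $O$ is covered by open sets $U$ such that every loop in $f^{-1}(U)$ represents a conjugacy class in $\Gamma$. Then $\ker f_*\subset\Gamma$.*

*Proof.* The regular covering of $V$ with group $\pi_1V/\Gamma$ is trivial over each $f^{-1}(U)$. Its transition functions are constant on the preimage of each component of $U\cap U'$. They therefore define a principal $\pi_1V/\Gamma$-covering of $O$ that pulls back to the given covering. So $\pi_1V\to\pi_1V/\Gamma$ factors through $f_*$. ∎

**Lemma 4.3.** *Let $O\subset B$ be a nonempty connected open set of regular points.*

- *(a) If $k$ is odd and $O$ is simply connected, each component of $W_O$ is simply connected.*
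- *(b) If $k=2$ and $\pi_1O$ is abelian, then $(g,w):W_O\to O\times S^1$ is a $\pi_1$-isomorphism.*

*Proof.* Each $x\in O$ has a neighbourhood $U$ and a block $E\cong D^k\times S$ with $W_U\subset E\subset W_O$. For (a), apply Lemma 4.2 with $\Gamma=1$ to each component of $W_O$.

For (b), let $\widetilde W_O$ be the infinite cyclic covering induced by $w$. By (2), its part over any nonempty connected open subset of $O$ is connected. The map $w_*:\pi_1E\to\mathbb Z$ is onto, hence an isomorphism, so the preimage of $E$ in $\widetilde W_O$ is simply connected. By Lemma 4.2, $\pi_1\widetilde W_O\to\pi_1O$ is injective. Thus $\pi_1W_O$ injects into $\pi_1O\times\mathbb Z$ and is abelian. Now apply (2). ∎

## 5. Straightening over a ball

**Proposition 5.1.** *Let $g$ be a homology bundle, and let $\Omega$ be a round open ball whose closure lies in $B$ and consists of regular points. There is a homeomorphism $j:\Omega\times S\to W_\Omega$ such that*
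$$\sup_{s\in S}|g(j(x,s))-x|\to0\quad\text{as }x\to\partial\Omega. \tag{4}$$

*Proof for $k=3$.* Apply (T3) to the two maps $W_\Omega^\pm\to\Omega$, with $\varepsilon(x)=\frac12\operatorname{dist}(x,\partial\Omega)$, and take the inverses of the resulting homeomorphisms.

*Proof for $k=1$.* Lemma 3.1, applied over subintervals, gives a bi-infinite sequence of disjoint spheres that separate the ends of $W_\Omega$ and tend to those ends. By Lemma 4.3, $W_\Omega$ is simply connected. By van Kampen's theorem, so are the regions between consecutive spheres. By (T1), each region is $S^2\times[0,1]$. Hence $W_\Omega\cong\Omega\times S^2$ by a homeomorphism matching the ends, which gives (4).

*Proof for $k=2$.* By Lemma 4.3, $w$ identifies $\pi_1W_\Omega$ with $\mathbb Z$. Since $H_2(W_\Omega)=0$, every sphere in $W_\Omega$ bounds a compact region. By (2), the generator of $\pi_1W_\Omega$ can be represented outside this region, so the region is simply connected. By (T1), $W_\Omega$ is irreducible.

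Take a locally finite rectilinear triangulation of $\Omega$ in which $\operatorname{diam}t<\operatorname{dist}(t,\partial\Omega)$ for each triangle $t$. Let $G$ be its 1-skeleton and $z_t$ the barycentre of $t$. Choose a convex open neighbourhood $O_t$ of $t$ that lies within $\frac12\operatorname{dist}(t,\partial\Omega)$ of $t$ and whose closure contains no vertex outside $t$. The family $\{O_t\}$ is locally finite in $\Omega$.

Choose disjoint small round discs $U_v$ about the vertices. For each edge $\sigma=vv'$, choose a thin open rhombus $\Lambda_\sigma$ with diagonal $\sigma$, and put $V_\sigma=U_v\cup\Lambda_\sigma\cup U_{v'}$. We arrange that:

- the rhombi are disjoint and contain no vertices;
- $\Lambda_\sigma$ meets $U_v$ only if $v\in\sigma$, and $O_t$ meets $U_v$ only if $v\in t$;
- if $\sigma\subset t$, the convex hull of $V_\sigma$ lies in $O_t-z_t$.

*Vertices.* Choose a solid torus block $E_v\subset W_{U_v}$ at each vertex $v$.

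*Edges.* Let $\sigma=vv'$. Choose an open annulus $A\cong S^1\times(0,1)$ in $\Lambda_\sigma$, with angular coordinate $\theta:A\to S^1$, that passes close to both $v$ and $v'$. More precisely, we require disjoint open arcs $I,I'\subset S^1$ with
$$W_{\theta^{-1}(I)}\subset\operatorname{int}E_v,\qquad W_{\theta^{-1}(I')}\subset\operatorname{int}E_{v'}.$$
This is possible because $g$ is proper.

Lemma 3.1 gives a torus $T\subset W_A$ on which $(\theta g,w):T\to S^1\times S^1$ is an $H_1$-isomorphism. Generic level sets of a PL approximation to $\theta g|T$ are homologically nontrivial in $T$. Taking levels in $I$ and $I'$, we find essential circles of $T$ in $\operatorname{int}E_v$ and in $\operatorname{int}E_{v'}$. On these circles $\theta g$ has degree zero, so $w$ has degree $\pm1$. They cobound an annulus $A_\sigma\subset T$. Since $A_\sigma\subset W_{\Lambda_\sigma}$, the annuli for different edges are disjoint.

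Make the annuli transverse to the tori $\partial E_v$. Consider a circle of $A_\sigma\cap\partial E_v$. Its image under $g$ lies in the contractible set $\Lambda_\sigma\subset B-v$. Its class in
$$H_1(\partial E_v)\cong H_1(W-K_v)\cong H_1(B-v)\oplus\mathbb Z$$
is therefore $(0,\pm1)$ if it is essential in $A_\sigma$, and zero otherwise. So it is either essential in both surfaces or inessential in both.

Each of $\partial E_v$ and $\partial E_{v'}$ separates the two boundary circles of $A_\sigma$, and so meets $A_\sigma$ in an essential circle. Replace $A_\sigma$ by a subannulus between two consecutive essential circles, one on each torus.

Next remove the inessential circles. Take one that is innermost on $\partial E_v$. The disc it bounds there has interior disjoint from all the annuli. Replace the disc it bounds in its annulus by a push-off of this disc. This reduces the number of intersection circles and keeps the annuli embedded and disjoint. Each annulus is changed only finitely many times.

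We obtain disjoint annuli $A_\sigma\subset W_{V_\sigma}$ that meet the blocks only in their boundary circles. These circles are disjoint longitudes of the blocks, since $w$ has degree $\pm1$ on them. Choose coordinates $E_v\cong D^2\times S^1$ in which they have the form $\text{point}\times S^1$, and extend the annuli radially to the cores. Orienting the cores by $w$, we get an embedding
$$j:G\times S^1\to W_\Omega,\qquad j(v\times S^1)\subset W_{U_v},\quad j(\sigma\times S^1)\subset W_{V_\sigma},$$
such that $wj$ has degree one on each circle $x\times S^1$. After precomposing with $(x,s)\mapsto(x,\lambda(x)s)$ for a suitable map $\lambda:G\to S^1$, we may assume that $wj|G\times1$ is null-homotopic.

*Triangles.* The torus $T_t=j(\partial t\times S^1)$ lies in $W_{O_t}$. Since $H_2(W_{O_t})=0$, it bounds a compact connected region $R_t\subset W_{O_t}$. The straight-line homotopy shows that $gj|\partial t\times1$ winds once about $z_t$. By (2), the map
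$$H_1(T_t)\to H_1(W-K_{z_t})$$
is an isomorphism. The boundary torus of a compact orientable 3-manifold never injects on $H_1$, so $R_t$ meets $K_{z_t}$. As this fibre is connected and misses $T_t$, it lies in $\operatorname{int}R_t$.

Since $\pi_1W_\Omega=\mathbb Z$, the loop theorem gives a compressing disc for $T_t$. By the preceding paragraph, the disc cannot lie outside $R_t$. Irreducibility now shows that $R_t$ is a solid torus. The map $w_*:H_1(R_t)\to\mathbb Z$ is onto, hence an isomorphism, so $j(\partial t\times1)$ is a meridian. Therefore $j|\partial t\times S^1$ extends to a homeomorphism $t\times S^1\to R_t$.

Every point of $G-\partial t$ can be joined within $G-\partial t$ to a vertex $v\notin t$, and $j(v\times S^1)$ misses $W_{O_t}$. So $\operatorname{int}R_t$ misses $j(G\times S^1)$ and is a component of its complement. Different triangles give different components, since their frontiers differ.

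The extensions thus form a continuous injection $j:\Omega\times S^1\to W_\Omega$. It is an open map by invariance of domain. Its image is closed because $\{R_t\}$ is locally finite. Hence it is a homeomorphism. Finally, $gj(t\times S^1)\subset O_t$ gives (4). ∎

**Corollary 5.2.** *Define $\tilde g:W\to B$ to be $\operatorname{pr}_\Omega\circ j^{-1}$ on $W_\Omega$ and $g$ elsewhere. Then $\tilde g$ is a homology bundle, and every point of $\overline\Omega$ is regular for $\tilde g$.*

*Proof.* The map is continuous by (4). It is proper because it agrees with $g$ outside a compact set. Its fibres over $B-\Omega$ are those of $g$. Its fibres over $\Omega$ are the spheres $j(x\times S)$, which satisfy (3) because $wj$ is a homology isomorphism. So $\tilde g$ is a homology bundle. Points of $\partial\Omega$ remain regular because their fibres are unchanged. At points of $\Omega$, the product structure supplies the blocks. ∎

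## 6. Complements in the mapping cylinder

Let $g:W\to B$ be a homology bundle, with cylinder projection $\pi:N(g)\to B$. For open sets $O'\subset O\subset B$, put
$$L(O,O')=\pi^{-1}(O)-(O-O').$$
This space is the union of the open sets $W_O\times[0,1)$ and $\pi^{-1}(O')\simeq O'$, which meet in $W_{O'}\times[0,1)$. In particular, $L(U,U-x)=\pi^{-1}(U)-x$.

**Lemma 6.1.**

- *(a) If $U$ is a round ball centred at $x$, then $L(U,U-x)$ has the homology of $S^3$.*
- *(b) If moreover $U$ consists of regular points, then $L(U,U-x)$ is simply connected.*
- *(c) Suppose that $L(U,U-x)$ is simply connected for every round ball $U\subset B$ with centre $x$. Then $L(Q,Q')$ is simply connected for every open ball $Q\subset B$ and every nonempty contractible open set $Q'\subset Q$.*

*Proof.* (a) The map $(g,w)$ induces a map from $L(U,U-x)$ to the corresponding space for the projection $U\times S\to U$. That space is $U\times D^{4-k}-(x,0)$. By (2) and Mayer–Vietoris, the map is a homology isomorphism.

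For (b) and (c) we first make a definition. When $k=2$, a *fibre loop* is a loop of $w$-degree one in $W_O$, where $O$ is an open ball of regular points. By Lemma 4.3, it generates $\pi_1W_O$. If $Q$ is open and connected, its regular points form a connected open set, by Proposition 4.1. Using chains of overlapping balls, we see that all fibre loops over balls in $Q$ are freely homotopic in $W_Q$.

Now let $U$ be a round ball centred at $x$ such that $U-x$ consists of regular points. By Proposition 4.1, every $x$ has such a neighbourhood. Lemma 4.3, applied over the components of $U-x$, and van Kampen's theorem give
$$\pi_1L(U,U-x)\cong\begin{cases}\pi_1W_U,&k=1,\\ \pi_1W_U/\langle\!\langle\text{a fibre loop}\rangle\!\rangle,&k=2,\\ \pi_1W_U^+*\pi_1W_U^-,&k=3.\end{cases} \tag{5}$$
For $k=2$ we have used that $\pi_1W_{U-x}\to\pi_1(U-x)$ is onto, with kernel generated by a fibre loop.

(b) This follows from (5) and Lemma 4.3, applied over $U$.

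(c) Cover $Q$ by round balls $U\subset Q$ as above. The groups in (5) are trivial by hypothesis. If $k$ is odd, Lemma 4.2 shows that each component of $W_Q$ is simply connected. If $k=2$, apply Lemma 4.2 with $\Gamma$ the normal closure of a fibre loop in $\pi_1W_Q$. It shows that $\Gamma=\pi_1W_Q$, and the fibre loop may be chosen in $W_{Q'}$.

In every case, each component of $W_Q$ contains exactly one component of $W_{Q'}$, and its fundamental group is normally generated by the image of the fundamental group of that component. Since $\pi^{-1}(Q')$ is contractible, van Kampen's theorem gives the result. ∎

## 7. Trading cells for handles

Call a point $x$ of an ENR *negligible* if it has arbitrarily small connected open neighbourhoods $O$ such that $O-x\to O$ is a $\pi_1$-isomorphism. Every point of a 4-manifold is negligible. We use two remarks.

**(N1)** If $x$ is negligible, then $O-x\to O$ is a $\pi_1$-isomorphism for every connected open neighbourhood $O$ of $x$. To see this, apply van Kampen's theorem to $O=(O-x)\cup O'$, where $O'\subset O$ is as in the definition.

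**(N2)** For $x\in X\subset N(g)$ with $Y$ compact, it suffices to check the condition on the sets $\pi^{-1}(U)$, for arbitrarily small connected open neighbourhoods $U$ of $x$ in $X$. Indeed, the sets $\pi^{-1}(U)-Y\times[0,1-\varepsilon]$ form a neighbourhood basis at $x$. Their inclusions into $\pi^{-1}(U)$ are homotopy equivalences, both before and after deleting $x$.

In this section, $Y$ is a closed 3-manifold and $X$ is a finite CW complex of dimension at most 3. Call $g:Y\to X$ *admissible* if $N(g)-Y$ is a homology 4-manifold all of whose points are negligible. This is a local condition on the space $N(g)-Y$.

A *resolution* of $N(g)$ is a cell-like map $f:M\to N(g)$ from a compact 4-manifold such that $\partial M=f^{-1}(Y)$ and $f$ is a homeomorphism over a neighbourhood of $Y$.

**Lemma 7.1.** *If $N(g)-Y$ is a homology 4-manifold, then $N(g)$ has a resolution, and the domains of any two resolutions are homeomorphic.*

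*Proof.* Every component of $N(g)-Y$ meets the manifold $Y\times(0,1)$, since a complex of dimension at most 3 is not a homology 4-manifold. So (T6a) gives a cell-like map from a manifold onto $N(g)-Y$. By (T6b), its restriction over $Y\times(0,1)$ can be replaced by a homeomorphism, with error tending to zero at $X$. The fibres over $X$ do not change. Adjoining $Y$ gives a resolution.

For uniqueness, apply (T6b) over $N(g)-Y$, with $\varepsilon$ tending to zero at $Y$. The resulting homeomorphism of interiors extends over the boundaries. ∎

**Proposition 7.2.** *If $g:Y\to X$ is admissible, then $N(g)$ has a resolution whose domain is a handlebody with one $i$-handle for each $i$-cell of $X$.*

*Proof.* We use induction on $k=\dim X$. If $k=0$, then $N(g)$ is the disjoint union of the cones on the closed 3-manifolds $g^{-1}(v)$, $v\in X$. By (N1), these are simply connected. By (T1), the cones are 4-balls.

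Let $k\ge1$, and let $X'$ be the $(k-1)$-skeleton. For each open $k$-cell $e$, let $\Phi_e:D^k\to X$ be its characteristic map and $\varphi_e:S^{k-1}\to X'$ its attaching map. The cell $e$ is open in $X$, and we identify it with $B$ by $\Phi_e$.

**Step 1. Over each $k$-cell, an admissible map is a homology bundle.**

Put $W=g^{-1}(e)$. For an open ball $U\subset e$, the space $Z_U=\pi^{-1}(U)-Y$ is a contractible homology 4-manifold. It contains $U$ as a closed subset, with complement $W_U\times(0,1)$. By (T4), $W_U$ is orientable and
$$\widetilde H_{i-1}(W_U)\cong H_i(Z_U,Z_U-U)\cong H_c^{4-i}(U).$$
Thus $W_U$ has the homology of $S=S^{3-k}$. By naturality, $W_U\to W$ is a homology isomorphism.

There is a map $w:W\to S$ inducing a homology isomorphism. This is clear for $k=2,3$. For $k=1$, represent a generator of $H^2(W)$ by a map to $\mathbb{CP}^\infty$ and deform it into the 3-skeleton $S^2$. Passing to the limit over balls $U$ about a point gives (3).

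**Step 2. We may assume that $g$ is a product projection over a neighbourhood of $\Phi_e(\frac12D^k)$, for every $k$-cell $e$.**

By Proposition 4.1, we can reparametrize $\Phi_e$, without changing $\varphi_e$, so that $d_e=\Phi_e(\frac34D^k)$ consists of regular points. Apply Corollary 5.2 over the interior of each $d_e$. This gives a map $\tilde g:Y\to X$ with the required product structure.

The map $\tilde g$ is admissible. Over $X-\bigcup d_e$, its cylinder agrees with that of $g$. At a point of $d_e$, Lemma 6.1(a) gives the correct local homology, and Lemma 6.1(b) with (N2) gives negligibility. The remaining points are manifold points.

Let $b:X\to\overline X$ collapse each $d_e$ to a separate point. Then $\overline X\cong X$ and $bg=b\tilde g$. There are cell-like maps
$$N(g)\longrightarrow N(bg)\longleftarrow N(\tilde g),$$
both equal to the identity on $Y\times[0,1)$. Resolutions of $N(g)$ and of $N(\tilde g)$ therefore both give resolutions of $N(bg)$. By (T5) and Lemma 7.1, their domains are homeomorphic. So we may replace $g$ by $\tilde g$.

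**Step 3. Collapsing the outer parts of the cells preserves admissibility.**

Define $c:X\to X$ to be the identity on $X'$, and set
$$c(\Phi_e(r\theta))=\Phi_e(\min(2r,1)\,\theta),\qquad\theta\in S^{k-1},\quad 0\le r\le1.$$
It induces a map $q:N(g)\to N(cg)$ that is the identity on $Y\times[0,1)$. The only fibres of $q$ that can be nontrivial lie over points $x\in X'$. Such a fibre is
$$F=c^{-1}(x)=\{x\}\cup\bigcup_e\Phi_e\bigl(C_e\times[\tfrac12,1)\bigr),\qquad C_e=\varphi_e^{-1}(x),$$
in polar coordinates $(\theta,r)$. This is the cone on the compact set $\bigsqcup C_e$, so it is contractible. Hence $q$ is cell-like, and $N(cg)-Y$ is a homology 4-manifold.

Over each open $k$-cell, $cg$ is a product projection, so its cylinder is a manifold there. It remains to show that each $x\in X'$ is negligible in $N(cg)$.

Let $U$ be a connected open neighbourhood of $x$ in $X$, and put
$$O=\pi^{-1}(c^{-1}U)\subset N(g).$$
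This set is connected. By (T5) and (N2), it suffices to show that $O-F\to O$ is a $\pi_1$-isomorphism. By (N1), $O-x\to O$ is one. We will pass from $O-F$ to $O-x$ in finitely many steps, each a $\pi_1$-isomorphism.

By compactness, $F-x$ is covered by finitely many sectors
$$Q_i=\Phi_{e_i}\bigl(A_i\times(\tfrac12-\eta,1)\bigr)\subset c^{-1}U,\qquad i=1,\dots,m.$$
Here $0<\eta<\frac12$, and $A_i\subset S^{k-1}$ is an open $(k-1)$-ball, which is a single point if $k=1$. Each $Q_i$ is an open ball in $e_i$. Put
$$O_0=O-F,\qquad O_i=O_{i-1}\cup\pi^{-1}(Q_i),$$
so that $O_m=O-x$. Then $O_{i-1}\cap\pi^{-1}(Q_i)=L(Q_i,Q_i')$, where
$$Q_i'=Q_i-\Phi_{e_i}\bigl(C_i'\times[\tfrac12,1)\bigr),\qquad C_i'=(C_{e_i}\cap A_i)-\bigcup_{l<i,\ e_l=e_i}A_l.$$

The set $C_i'$ is closed in $A_i$, so $Q_i'$ is open. It deformation retracts radially onto $\Phi_{e_i}(A_i\times\{\frac12-\frac\eta2\})$, so it is contractible.

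By Step 1, $g$ is a homology bundle over $e_i$. The hypothesis of Lemma 6.1(c) holds by (N1), since the cylinder over a ball is contractible. Hence $L(Q_i,Q_i')$ is simply connected. Since $\pi^{-1}(Q_i)$ is contractible, van Kampen's theorem shows that $O_{i-1}\to O_i$ is a bijection on path components and an isomorphism on their fundamental groups. As $O_m$ is connected, $O_0\to O_m$ is a $\pi_1$-isomorphism. Thus $cg$ is admissible.

**Step 4. The space $N(cg)$ is a mapping cylinder over $X'$ with $k$-handles attached.**

By Step 2, we can identify $g^{-1}(\Phi_e(\frac12D^k))$ with $D^k\times S$ so that $cg(z,s)=\Phi_e(z)$. Let $Y^\circ$ be the compact 3-manifold obtained from $Y$ by removing the interiors of these sets. Then $cg(Y^\circ)\subset X'$.

Regard $D^{4-k}$ as the cone on $S$. Then $N(cg)$ is the union of the mapping cylinder of $cg:Y^\circ\to X'$ and one copy of $D^k\times D^{4-k}$ for each $e$. The gluing identifies, for $\theta\in S^{k-1}$, the point $(\theta,0)$ with $\varphi_e(\theta)$, and the radii of $\theta\times D^{4-k}$ with the cylinder lines starting on $\theta\times S\subset\partial Y^\circ$.

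In each copy, take $\frac12D^k\times D^{4-k}$ as a handle. The closure of the remainder is
$$S^{k-1}\times\bigl([\tfrac12,1]\times D^{4-k}\bigr).$$
The convex body $[\frac12,1]\times D^{4-k}$ is a cone with apex $(1,0)$ and base the $(4-k)$-disc
$$\Delta=\bigl(\{\tfrac12\}\times D^{4-k}\bigr)\cup\bigl([\tfrac12,1]\times S\bigr).$$
The cone lines starting on $\partial\Delta=\{1\}\times S$ are exactly the radii used in the gluing. Define the closed 3-manifold
$$Y'=Y^\circ\cup\bigsqcup_e\,(S^{k-1}\times\Delta).$$
Define $g':Y'\to X'$ to be $cg$ on $Y^\circ$, and $(\theta,\delta)\mapsto\varphi_e(\theta)$ on the piece belonging to $e$.

The cone lines and cylinder lines together identify $N(cg)$ with $N(g')$ plus one $k$-handle for each $e$. The handle is attached along
$$S^{k-1}\times\{\tfrac12\}\times D^{4-k}\subset Y'.$$
In particular, $N(g')-Y'$ is an open subset of $N(cg)-Y$. By Step 3, $g'$ is admissible.

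**Conclusion.** By induction, $N(g')$ has a resolution $H'\to N(g')$, where $H'$ has one $i$-handle for each $i$-cell of $X'$. This map is a homeomorphism near the boundary, so we can attach the same $k$-handles to $H'$. We obtain a resolution $H\to N(cg)$, where $H$ has one $i$-handle for each $i$-cell of $X$.

By Lemma 7.1, $N(g)$ has a resolution $M\to N(g)$. Its composite with $q$ is another resolution of $N(cg)$. Hence $M\cong H$, again by Lemma 7.1. ∎

## 8. Proofs of the theorems

*Proof of Theorem B.* First suppose that $\dim X\le3$. Since $N(g)$ is a manifold with boundary $Y$, the map $g$ is admissible and the identity of $N(g)$ is a resolution. Proposition 7.2 and Lemma 7.1 give the required handle decomposition.

In general, invariance of domain shows that $\dim X\le4$ and that each open 4-cell is open in $N(g)$. So $g(Y)$ lies in the 3-skeleton $X^3$. Remove the open ball of radius $\frac12$ from each 4-cell. What remains is a compact 4-manifold with boundary $Y\sqcup\bigsqcup S^3$. It is the mapping cylinder of the map
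$$Y\sqcup\bigsqcup S^3\to X^3$$
given by $g$ and the attaching maps of the 4-cells. Apply the first case, and put the balls back as 4-handles. ∎

*Proof of Theorem A.* Smooth manifolds are triangulable, so they have CW structures. For the converse we may assume that $M$ is connected. If $M$ is noncompact, it is smoothable by [Q1]; see also [FQ, §8.2].

If $M$ is compact, any CW structure on it is finite. Apply Theorem B with $X=M$ and $g$ the inclusion of $\partial M$. Then $N(g)$ is $M$ with an external collar, so $N(g)\cong M$. Hence $M$ has a handle decomposition with one $i$-handle for each $i$-cell. The attaching maps are tame embeddings into 3-manifolds, so they can successively be isotoped to smooth embeddings. Thus $M$ is homeomorphic to a smooth handlebody with the same numbers of handles. ∎

**Remark.** Quinn's theorems (T6) serve only to identify the homeomorphism type. The cell-like maps in Steps 2 and 3 are homotopy equivalences that restrict to the identity on $Y$. So without (T6), the same induction shows that a closed 4-manifold with a CW structure is homotopy equivalent to a closed smooth 4-manifold. By Rokhlin's theorem, this already excludes the $E_8$ manifold.

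## References

[A] S. Armentrout, *Cellular decompositions of 3-manifolds that yield 3-manifolds*, Mem. Amer. Math. Soc. 107 (1971).

[AM] S. Akbulut and J. McCarthy, *Casson's Invariant for Oriented Homology 3-Spheres*, Princeton Univ. Press, 1990.

[B] G. Bredon, *Sheaf Theory*, 2nd ed., Springer, 1997.

[BL] J. Bryant and R. Lacher, *Mapping cylinder neighborhoods of one-complexes in four-space*, Trans. Amer. Math. Soc. 164 (1972), 333–339.

[F] M. Freedman, *The topology of four-dimensional manifolds*, J. Differential Geom. 17 (1982), 357–453.

[FQ] M. Freedman and F. Quinn, *Topology of 4-Manifolds*, Princeton Univ. Press, 1990.

[FZ] M. Freedman and D. Zuddas, *Certifying a compact topological 4-manifold*, arXiv:1810.05988.

[H] W. Haken, *Some results on surfaces in 3-manifolds*, in Studies in Modern Topology, Math. Assoc. Amer., 1968, 39–98.

[Hu] L. Husch, *Approximating approximate fibrations by fibrations*, Canad. J. Math. 29 (1977), 897–913.

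[J] W. Jaco, *Lectures on Three-Manifold Topology*, CBMS Regional Conf. Ser. in Math. 43, Amer. Math. Soc., 1980.

[KPR] D. Kasprowski, M. Powell and A. Ray, *Counterexamples in 4-manifold topology*, arXiv:2203.13332.

[KS] R. Kirby and L. Siebenmann, *Foundational Essays on Topological Manifolds, Smoothings, and Triangulations*, Princeton Univ. Press, 1977.

[L] R. Lacher, *Cell-like mappings and their generalizations*, Bull. Amer. Math. Soc. 83 (1977), 495–552.

[LW] R. Lacher and A. Wright, *Mapping cylinders and 4-manifolds*, in Topology of Manifolds, Markham, 1970.

[Ma] C. Manolescu, *Lectures on the triangulation conjecture*, arXiv:1607.08163.

[Mc] D. McMillan, Jr., *Acyclicity in three-manifolds*, Bull. Amer. Math. Soc. 76 (1970), 942–964.

[MT] J. Morgan and G. Tian, *Ricci Flow and the Poincaré Conjecture*, Amer. Math. Soc., 2007.

[Q1] F. Quinn, *Ends of maps. III: Dimensions 4 and 5*, J. Differential Geom. 17 (1982), 503–521.

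[Q2] F. Quinn, *An obstruction to the resolution of homology manifolds*, Michigan Math. J. 34 (1987), 285–291.

[S] L. Siebenmann, *Approximating cellular maps by homeomorphisms*, Topology 11 (1972), 271–294.

[W] A. Wright, *Mappings from 3-manifolds onto 3-manifolds*, Trans. Amer. Math. Soc. 167 (1972), 479–495.
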